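\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}\newcommand{\M}{\mathcal M}\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}\DeclareMathOperator{\Tr}{Tr}

\title{Singularities on arithmetic Fano type fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove Shokurov's conjecture on singularities of Fano type fibrations in mixed characteristic, at every prime above a bound that depends only on the relative dimension $d$. In particular, the same primes work for every $\epsilon$. At these primes the lc thresholds of the fibres of an $\epsilon$-lc fibration are at least $c(d)\epsilon^{2^d}$, and the exponent is optimal. Neither resolution of singularities nor the minimal model program is assumed in mixed characteristic.
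\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

Our schemes are Noetherian and excellent and carry a dualising complex.

Let $f\colon X\to Z$ be a contraction of normal integral schemes, and let $(X,B)$ be a pair with $K_X+B\sim_\Q0/Z$. For a prime divisor $P$ over $Z$ put
$$t_P=\inf_E\frac{a(E,X,B)}{e(E/P)}.$$
Here $E$ runs through the prime divisors over $X$ which dominate $P$, and $e(E/P)$ is the ramification index. The coefficient of $P$ in the discriminant b-divisor ${\bf B}_Z$ is $1-t_P$.

Shokurov conjectured that $t_P\ge\delta(d,\epsilon)>0$ if $(X,B)$ is $\epsilon$-lc, $f$ has relative dimension $d$, and $-K_X$ is big over $Z$. Birkar proved this for varieties in characteristic zero \cite[Theorem 1.1]{B2}, and Birkar and Chen weakened the hypothesis on horizontal singularities \cite{BC}. Chen found bounds of the optimal order $\epsilon^{2^d}$ when $d=1$ \cite{C1} and in the toric case \cite{C2}, which Alexeev and Borisov had studied earlier \cite{AB}. Birkar's proof uses resolutions, the minimal model program (MMP) and complements on the total space. In mixed characteristic these are available only in low dimension.

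\bigskip
\noindent\textbf{\textsf{Fano type fibrations in mixed characteristic.}}
Recall that a field $k$ of characteristic $p$ is F-finite if $[k:k^p]<\infty$.

\begin{thm}\label{main}
For each $d\in\N$ there are $p_0\in\N$ and $c\in\R^{>0}$, depending only on $d$, with the following property. Let $f\colon X\to Z$ be a contraction of normal integral schemes whose function fields have characteristic zero. Let $B$ be a $\Q$-boundary, $P$ a prime divisor over $Z$, and $\epsilon\in(0,1]$. Suppose that
\begin{itemize}
\item the generic fibre of $(X,B)$ is klt of dimension $d$,
\item $K_X+B\sim_\Q0/Z$ and $-K_X$ is big over $Z$,
\item the residue field of $P$ is F-finite of characteristic $p>p_0$, and
\item $a(E,X,B)\ge\epsilon$ for every $E$ dominating $P$.
\end{itemize}
Then $t_P\ge c\,\epsilon^{2^d}$, and the infimum defining $t_P$ is attained.
\end{thm}

The essential point is that $p_0$ does not depend on $\epsilon$. For a fixed prime $p>p_0$ the theorem covers all Fano type generic fibres of dimension $d$, although these do not form a bounded family. So the whole conjecture holds over the corresponding arithmetic bases.

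\begin{cor}\label{shok}
For $d\in\N$ and $\epsilon>0$ there is $\delta>0$ as follows. Let $Z$ be flat and of finite type over $\Z[1/p_0!]$, or over a discrete valuation ring of characteristic $(0,p)$ with F-finite residue field and $p>p_0$. Let $X\to Z$ be a contraction of relative dimension $d$. If $B$ is a $\Q$-boundary, $(X,B)$ is $\epsilon$-lc, $K_X+B\sim_\Q0/Z$, and $-K_X$ is big over $Z$, then all coefficients of ${\bf B}_Z$ are at most $1-\delta$.
\end{cor}

\begin{cor}\label{mult}
Let $\OO$ be a discrete valuation ring of characteristic $(0,p)$ with F-finite residue field and $p>p_0$. Let $X\to\Spec\OO$ be a contraction of relative dimension $d$ with $X$ $\epsilon$-lc and $-K_X$ ample. Then every component of the closed fibre has multiplicity at most $c^{-1}\epsilon^{-2^d}$.
\end{cor}

The exponent cannot be lowered. The toric Fano fibrations in \cite{C2} have fibre multiplicity of order $\epsilon^{-2^d}$, and their fans define toric schemes over $\Z_{(p)}$ with the same multiplicities and minimal log discrepancies.

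The natural remaining question is whether Theorem \ref{main} holds for $p\le p_0(d)$. We do not settle it. Our $p_0$ and $c$ are not explicit, and we make no claim about nefness of the moduli b-divisor.

\bigskip
\noindent\textbf{\textsf{About the proof.}}
The threshold $t_P$ is the infimum of a function on valuations of the generic fibre. We use Birkar's theorems on that fibre, which has characteristic zero, to break it into a tower of fibrations with fibres bounded in terms of $d$ alone. Two results then let us descend the tower.

The first approximates any valuation on a bounded variety by a monomial one of bounded degree, with a gain in log discrepancy (Theorem \ref{approx}). The second, valid for every prime, compares the thresholds over different valuations of the base (Theorem \ref{compare}). We apply it to fibre powers, as in Viehweg's trick \cite{V}, and it takes the place of the canonical bundle formula. Dirichlet approximation gives the final estimate.

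Several ingredients are borrowed. Projection along lines and the use of differences of roots appear, in characteristic zero, in Jiao \cite{J}, who relates them to work of Musta\c t\u a. Lemma \ref{level}(2) is a form of Demailly approximation. Measuring log discrepancies by $p^{-1}$-linear maps is due to Canton \cite{Ca}, building on Cascini, Musta\c t\u a and Schwede. Lemma \ref{lift} adapts the lifting theorems of \cite{BMP,TY}. Towers of Mori fibre spaces are used in a similar way in \cite{BDS}.

\bigskip
\noindent\textbf{\textsf{Plan of the paper.}}
Section 2 fixes notation and Section 3 proves the approximation theorem. Sections 4 and 5 prove the comparison theorem. Section 6 treats towers, and Section 7 deduces the results above.

\section{\bf Preliminaries}

\subsection{Valuations}
A \emph{ground field} is a field $K$ of characteristic zero with a non-trivial discrete valuation, with values in $\Q$, whose residue field $k$ is F-finite of characteristic $p>0$. Its valuation ring is $\OO$ and $\pi$ is a uniformiser. Field extensions are finitely generated. We call $F/K$ \emph{regular} if $K$ is algebraically closed in $F$.

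Except in Section 4, a \emph{valuation of $F/K$} extends the valuation of $K$ and is proportional to $\ord_E$, where $E$ is a component of the closed fibre of a normal projective model over $\OO$. Equivalently, its residue field has transcendence degree $\trdeg F/K$ over $k$. Its ramification index $e(v)$ is the multiplicity of $E$. This class is stable under restriction and under finite extension, and $(F,v)$ is again a ground field.

Let $\tilde F$ be the fraction field of the graded ring of $v$, and let $\tilde g$ be the initial form of $g\in F$. We say $v$ is \emph{monomial} in a transcendence basis $f=(f_1,\dots,f_n)$ if the $\tilde f_i$ are algebraically independent over $\tilde K$. This means that the value of a polynomial in $f$ is the least value of its terms. If moreover $F/K(f)$ is tamely ramified at $v$, we call $v$ \emph{tame}. Extensions of degree $<p$ are always tamely ramified.

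\subsection{Log discrepancies}
For a non-zero top form $\omega$ of $F/K$ put
$$A(v,\omega)=v(\pi)\Big(\frac{1+\ord_E\omega}{e(v)}-1\Big),$$
where the order is taken in the relative canonical sheaf over $\OO$. A \emph{$\Q$-form of index $I$} is an expression $\Omega=\beta^{-1/I}\omega$ with $\beta\in F^\times$. We set $A(v,\Omega)=A(v,\omega)-v(\beta)/I$ and $\mu(\Omega)=\inf_vA(v,\Omega)$. A subscript indicates the ground field when necessary.

\smallskip
(A1) If $K\subset L\subset F$, then $A_K(v,\omega'\wedge\omega'')=A_K(v|_L,\omega')+A_L(v,\omega'')$. This is transitivity of relative canonical sheaves.

(A2) Tamely ramified finite extensions do not change $A$. For any transcendence basis $f$ we have $A(v,d\log f)\ge0$, where $d\log f=\bigwedge df_i/f_i$. Equality holds if $v$ is monomial in $f$ and tamely ramified over $K(f)$. Indeed, the different has exponent at least $e-1$, with equality in the tame case. For $F=K(f)$ one uses the simple normal crossing pair formed by $(\PP^1_\OO)^n$, its toric boundary and its closed fibre.

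(A3) Let $F/K$ be regular and let $K'/K$ carry a tame valuation. For every valuation $v$ of $FK'/K'$ we have $A_{K'}(v,\Omega)\ge A_K(v|_F,\Omega)$. To see this, compute $A_K(v,\Omega\wedge d\log f)$ in two ways by (A1), where $f$ is the basis witnessing tameness. A \emph{Gauss base change} is the case $K'=K(s)$ in which we extend all given valuations monomially, with one common value on $s$. For these extensions equality holds.

(A4) Call $\Omega$ \emph{lc} if $-\Div\Omega$ has coefficients $\le1$ on a projective log resolution over $K$. Then $\mu(\Omega)>-\infty$. Indeed, cover the resolution by finitely many opens $(s_i\ne0)$, with $s_i$ sections of one ample bundle, on which $\Omega^I=h_i(d\log f^{(i)})^I$ with $h_i$ regular. Given $v$, choose $i$ with $v(s_j/s_i)\ge0$ for all $j$. As $h_i$ is integral over $K[s_j/s_i]$, its value is bounded below independently of $v$. Now use (A2).

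\subsection{Izumi's inequality}\label{izumi}
Let $F/K$ be regular, $D$ a Cartier divisor on a normal projective model over $K$, and $v,v'$ two valuations. Then there is $\Lambda$ such that $|v(g)-v'(g)|\le\Lambda m$ whenever $\Div g\ge-mD$.

By \cite{R}, divisorial valuations centred at the closed point of a normal excellent local ring are linearly comparable. Apply this at the vertex of the cone over a normal polarised $\OO$-model containing $v$ and $v'$, after scaling $g$ to a primitive section.

\subsection{Bases, charts and distance}
A \emph{base of size $r$} is a normal, geometrically integral projective variety $T$ of dimension $1\le n\le r$, with an effective very ample divisor $H$ satisfying $H^n\le r$. We put $L=K(T)$ and $V_M=\{g\in L:\Div g\ge-MH\}\cup\{0\}$. We fix $x_1,\dots,x_n\in V_1$ which, together with $1$, generate $\OO_T(H)$. We write $dx=\bigwedge dx_i$ and $A(w)=A(w,dx)$. Define
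$$\rho_M(w,w')=\frac1M\sup_{0\neq g\in V_M}|w(g)-w'(g)|,\qquad\rho=\sup_{M\ge1}\rho_M.$$
These are finite by \ref{izumi}. A \emph{chart of degree $\le N$} is a tuple $f$ in which $f_i\in K[x_1,\dots,x_i]$ involves $x_i$ and has degree $\le N$. Let $\M_N$ be the set of valuations that are monomial in such a chart. They are tame if $p>\max(r,N)$.

\begin{lem}\label{simul}
Let $\deg\ge0$ be a subadditive function on a commutative semigroup, and let $\ell_1,\dots,\ell_j$ be additive real functions on it. If every $g$ satisfies $|\ell_i(g)|\le\deg g$ for some $i$, then $|\ell_i|\le2j(j+1)\deg$ for one fixed $i$.
\end{lem}

\begin{proof}
Otherwise, after taking powers, there are $M>0$ and $g_i$ with $\deg g_i\le M$ and $|\ell_i(g_i)|>2j(j+1)M$. Consider $g=\prod g_i^{b_i}$ with $1\le b_i\le j+1$. Its degree is at most $j(j+1)M$. With the other exponents fixed, at most one value of $b_i$ gives $|\ell_i(g)|\le j(j+1)M$. So some choice of exponents violates the hypothesis.
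\end{proof}

\begin{lem}\label{finite}
Let $f$ be a chart of degree $\le N$, and let $\bar\rho$ be the distance on $K(f)$ defined by polynomials in $f$. Let $w$ be a valuation of $L$ with restriction $\bar w$ to $K(f)$. Then every valuation $\bar w'$ of $K(f)$ has an extension $w'$ with $\rho(w,w')\le C(r,N)\,\bar\rho(\bar w,\bar w')$.
\end{lem}

\begin{proof}
By B\'ezout's theorem, $[L:K(f)]$ and the degrees of the minimal equations of the $x_i$ over $K[f]$ are bounded. Let $0\ne g\in V_M$ have conjugates $g_i$ over $K(f)$. Its poles are bounded by $M$ times those of the $x_i$, so
\begin{equation}\label{charpoly}
\prod_i(1+zg_i)=Q_0^{-1}\sum_jQ_jz^j,\qquad Q_j\in K[f],\quad\deg Q_j\le CM.
\end{equation}
Giving $z$ the value $-s$ shows that $\Psi(s)=\sum\min(\bar w(g_i)-s,0)$ differs from its analogue for $\bar w'$ by at most $2CM\bar\rho$. Moreover
$$2\Psi(s)-\Psi(s-t)-\Psi(s+t)=\sum\max(0,t-|\bar w(g_i)-s|).$$
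This is at least $t$ for $s=w(g)$. If $t>8CM\bar\rho$, the same sum for $\bar w'$ is therefore positive. So some extension $w'$ has $|w'(g)-w(g)|\le8CM\bar\rho$. Apply Lemma \ref{simul}.
\end{proof}

\section{\bf Approximation by monomial valuations}

The aim of this section is the following statement.

\begin{thm}\label{approx}
Given $r$ and $D\ge1$, there are $N$ and $p_1$ such that, for $p>p_1$, every valuation $w$ on a base of size $r$ satisfies
$$\inf_{w'\in\M_N}\big(A(w')+D\rho(w,w')\big)\le A(w).$$
\end{thm}

By Lemma \ref{finite} and (A2) it is enough to treat $T=\PP^n$, which we assume in this section. Thus $V_l$ consists of the polynomials of degree $\le l$. By \ref{izumi} the unit ball of $w$ in $V_l$ is a lattice. So the $\tilde K$-span $\tilde V_l$ of the initial forms has dimension $\dim V_l\ge l^n/n!$.

\begin{lem}\label{count}
Let $W\ni1$ be a finite-dimensional subspace of an extension of a field $\kappa$, with $\trdeg\kappa(W)/\kappa=i$. Then $\lim_j\dim W^j/j^i\ge\dim W/(i+1)!$.
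\end{lem}

\begin{proof}
The scheme $Y=\operatorname{Proj}\bigoplus W^j$ is integral of dimension $i$, and the limit is $\deg Y/i!$. Successive generic hyperplane sections, taken over purely transcendental extensions, are integral and have $h^0(\OO)\le\deg Y$. The restriction sequences give $\dim W\le h^0(\OO_Y(1))\le(i+1)\deg Y$.
\end{proof}

Write $w'\preceq w$ if $w'\le w$ on $K[x]$ and $w'(x_i)=w(x_i)$ for all $i$.

\begin{lem}\label{level}
Let $w'\preceq w$, and put $\rho=\rho(w,w')$, $\rho_l=\rho_l(w,w')$ and $\sigma=A(w,d\log x)$.
\begin{enumerate}
\item If $w\in\M_l$, then $\rho\le(n+2)!\,\rho_l$.
\item In general, $\rho\le2\rho_l+2(n+2)\sigma/l$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $0\neq g\in V_M$.

(1) Choose products of $j$ elements of $V_l$ whose initial forms are a basis of $(\tilde V_l)^j$, and let $U\subset V_{jl}$ be their span. They are orthogonal for $w$, so $w-w'\le jl\rho_l$ on $U$. By Lemma \ref{count}, $\liminf_j\dim U/\dim V_{jl}\ge1/(n+1)!$.

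Put $b=\lfloor jl/((n+2)!M)\rfloor$. The subspace $g^bV_{jl-bM}$ has relative codimension at most $n/(n+2)!+o(1)$. So it meets $U\setminus\{0\}$ for large $j$. As $w\ge w'$, this gives $b(w(g)-w'(g))\le jl\rho_l$. Let $j\to\infty$.

(2) We use the test ideals of Ma and Schwede \cite[\S\S3--6]{MS}. Let $S$ be a complete regular local ring of mixed characteristic, $0\ne G\in S$ and $t\in\Q^{>0}$. Then $\tau=\tau([G]^t)$ satisfies
$$G^{jt}\in\tau^j\ \text{ if }jt\in\N,\qquad\ord_E\tau\ge t\ord_EG-a(E,\Spec S,0)\ \text{ for all }E.$$

Make a Gauss base change so that the uniformiser has an arbitrarily small value $\gamma$ and $e(w)=1$. This preserves $\preceq$, $\rho_l$ and $\sigma$. Rescale so that $w(x_i)=0$ and $g\in\OO[x]$ is primitive. Put $z_i=z_0x_i$, $S=\hat\OO[[z_0,\dots,z_n]]$ and $G=z_0^Mg$. Extend $w$ and $w'$ monomially to $S$ by giving $z_0$ a rational value $\lambda>0$.

The log discrepancy of $w$ over $S$ is $\sigma+\gamma+(n+1)\lambda$. Since $G$ has multiplicity $M$, the pair $(\Spec S,\frac1M\Div G)$ is lc \cite[2.10]{K}. Letting $\lambda\to0$ gives $w(g)\le M(\sigma+\gamma)$.

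Now take $\lambda=\sigma+\gamma$ and $t=l/2M$. Choose an element of $\tau$ of least $w'$-value, and a homogeneous part $z_0^ih$ attaining that value. Then
$$i\lambda+w'(h)\le tw'(G)\le l\lambda,\qquad i\lambda+w(h)\ge tw(G)-(n+2)\lambda.$$
The first inequality gives $i\le l$. After approximating coefficients we may thus assume $h\in V_l$. Subtracting, we find $l\rho_l\ge t(w(g)-w'(g))-(n+2)\lambda$. Let $\gamma\to0$.
\end{proof}

\subsection{Discs}
Put $y=x_n$ and $x'=(x_1,\dots,x_{n-1})$. Let $u$ be a valuation of $K(x')$, extended to an algebraic closure. For $a$ in this closure and $s\in\Q$, define
$$u_{a,s}\Big(\sum c_j(y-a)^j\Big)=\min_j(u(c_j)+js).$$
By the classification of residually transcendental extensions, these are exactly the valuations of $L$ over $u$. Roots of polynomials will mean roots in $y$, counted with multiplicity. A root $b$ \emph{lies in the disc} if $u(b-a)\ge s$.

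If $b$ is a root of a non-zero element of $V_l$ with $l<p$, adjoining $b$ is a tame extension. So (A1) and (A2) give
\begin{equation}\label{disc}
A(u_{a,s})\ge A(u)+\min(s,u(a-b)),
\end{equation}
with equality if $b$ lies in the disc. We call $u_{a,s}$ \emph{$(l,D)$-heavy} if some non-zero element of $V_l$ has at least $l/D$ roots in the disc.

\begin{lem}\label{move}
Let $u_{a,s}$ be $(l,D)$-heavy and let $u'$ be another valuation of $K(x')$. There is an $(l,2D^2)$-heavy $u'_{a',s'}$ with $s'\le s$ and $\rho(u_{a,s},u'_{a',s'})\le C(D)\rho(u,u')$. The constant does not depend on $l$.
\end{lem}

\begin{proof}
We may assume $\eta=\rho(u,u')>0$. Let $h\in V_l$ witness heaviness, with leading coefficient $c$ in $y$ and roots $a_1,\dots,a_m$. For $0\ne g\in V_M$ put
$$\gamma_i=u_{a_i,s}(g)/M,\quad\delta_{ij}=u(a_i-a_j),\quad\Psi(\gamma,\delta)=\sum_{i,j}\min(\gamma_i-\gamma,\delta_{ij}-\delta,0).$$
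Primes denote the same objects for $u'$. By the theorem on symmetric functions,
$$c^{2mM}\prod_{i,j}\big(1+z_1\,g(x',a_i+z_0)+z_2(a_i-a_j)^M\big)$$
is a polynomial of degree at most $3l^2M$ in $x'$. Give $z_0,z_1,z_2$ the values $s,-M\gamma,-M\delta$. Since $\deg c^{2mM}\le2l^2M$, we get $|\Psi-\Psi'|\le5l^2\eta$.

Fix a rational $t\in[40D^2\eta,41D^2\eta]$ and put $\gamma_0=u_{a,s}(g)/M$. Define
$$\phi(\gamma,\delta)=\min(\gamma,\delta,0)+t-\min(\gamma+t,\delta+t,0),\qquad\chi(\gamma,\delta)=\phi(\gamma,\delta)-\phi(\gamma-t,\delta).$$
Then $0\le\chi\le t$. Moreover $\chi=t$ if $\gamma=0\le\delta$, and $\chi=0$ if $|\gamma|\ge t$ or $\delta\le-t$. Hence $\sum\chi(\gamma_i-\gamma_0,\delta_{ij}-s)\ge tl^2/D^2$. This sum is a signed sum of four values of $\Psi$, so its analogue for $u'$ is at least $tl^2/2D^2$.

Consequently there is $i$ with $|\gamma'_i-\gamma_0|<t$ such that $\delta'_{ij}>s-t$ for at least $l/2D^2$ indices $j$. For this $i$,
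$$|u'_{a_i,s-t}(g)-u_{a,s}(g)|\le2tM.$$
At most $2D^2$ discs with parameter $s-t$ contain so many roots of $h$. Apply Lemma \ref{simul}.
\end{proof}

\begin{lem}\label{visible}
If $u\in\M_N$ with $N>2^nn!D$, and $u_{a,s}$ is $(l,D)$-heavy with $l<p$, then $u_{a,s}\in\M_N$.
\end{lem}

\begin{proof}
The initial form of $g\in K[x]$ is a polynomial in $z=\widetilde{y-a}$, with coefficients algebraic over $\widetilde{K(x')}$. Its degree is the number of roots in the disc. We must find $g\in V_N$ for which this degree is positive.

If there is none, $W=\tilde V_N$ has transcendence degree $n-1$. Let $h\in V_l$ have $m\ge l/D$ roots in the disc. As $m<p$, the initial form of $\partial_y^ih$ has degree $m-i$. Products of these derivatives give elements of $\tilde V_{jN}$ of every degree up to $m\lfloor jN/l\rfloor$. Lemma \ref{count} now yields
$$\dim V_{2jN}\ge m\lfloor jN/l\rfloor\dim W^j\ge(1-o(1))\frac{jN}{D}\cdot\frac{N^nj^{n-1}}{(n!)^2}.$$
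Letting $j\to\infty$ gives $N\le2^nn!D$, a contradiction.
\end{proof}

Call $w$ \emph{$(l,\theta)$-good} if, for each $i\le n$, its restriction $w_i$ to $K(x_1,\dots,x_i)$ satisfies $\rho(w_i,w')\le(i+2)!\,\rho_l(w_i,w')+\theta$ for all $w'\preceq w_i$.

\begin{prop}\label{good}
Given $n,D$, there are $N,C$ with the following property. If $l<p$, $\theta>0$ and $w$ is $(l,\theta)$-good, then some $w'\in\M_N$ satisfies $A(w')+D\rho(w,w')\le A(w)+C\theta$.
\end{prop}

\begin{proof}
We use induction on $n$, the case of no variables being trivial. Write $w=u_{a,s}$ and $D_1=(n+2)!D$. Let $s_0$ be the supremum of those $t\le s$ for which $u_{a,t}$ is $(l,D_1)$-heavy. Let $s_1\ge s_0$ be the supremum of those $t\le s$ whose disc contains a root of a non-zero element of $V_l$. By (\ref{disc}), $A(w)\ge A(u)+s_1$.

The polynomial $y^l$ shows that $t=w(y)$ is heavy. Choose a heavy rational $t\in[w(y),s_0]$ close to $s_0$. Then $u_{a,t}\preceq w$. The slope of $t\mapsto u_{a,t}(g)$ is the number of roots in the disc, so
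$$\rho_l(w,u_{a,t})\le(s_0-t)+(s_1-s_0)/D_1.$$
Since $w$ is good, we may assume
$$A(u)+t+D\rho(w,u_{a,t})\le A(w)+2D\theta.$$

Apply the induction hypothesis to $u$ with the constant $D\cdot C(D_1)$, where $C(D_1)$ comes from Lemma \ref{move}. This gives $u'$. That lemma then gives a heavy $w'=u'_{a',t'}$ with $t'\le t$ and $\rho(u_{a,t},w')\le C(D_1)\rho(u,u')$. By (\ref{disc}), $A(w')=A(u')+t'$. Adding the inequalities proves the estimate. Finally, Lemma \ref{visible} puts $w'$ in $\M_N$, with $N$ depending only on $n,D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
\emph{Step 1.} Let $N$ be given by Proposition \ref{good} for $D+1$. Among the charts of degree $\le N$, choose $f$ minimising
$$\sigma=A(w,d\log f)=A(w)+w(J_f)-\sum w(f_i),$$
where $J_f$ is the Jacobian. This is possible because these numbers are non-negative and lie in a discrete group. Fix $0<\zeta<1/(2D+4nN)$ and any positive $\sigma^+\ge\sigma$.

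\emph{Step 2.} Use bars for $K(f)$, with the $f_i$ as variables. Let $C_1$ be the constant of Lemma \ref{finite}, and put $D_2=(nN+D+1)C_1$. By Lemma \ref{level}(2), (A1) and (A2), $\bar w$ is $(l,2(n+2)\sigma^+/l)$-good for every $l$. Take $l$ large in terms of $n,D$, and assume $p>\max(l,N)$. Proposition \ref{good} gives $\bar w_2\in\M_{N_2}$ with
$$\bar A(\bar w_2)+D_2\bar\rho(\bar w,\bar w_2)\le\bar A(\bar w)+\zeta\sigma^+.$$
Lift it to $w_2$ by Lemma \ref{finite}. By tameness, $\bar A(\bar w)=A(w)+w(J_f)$, and likewise for $w_2$. Hence
$$A(w_2)+(D+1)\rho(w,w_2)\le A(w)+\zeta\sigma^+.$$

\emph{Step 3.} Composing charts shows $w_2\in\M_{NN_2}$. By Lemma \ref{level}(1) it is $(NN_2,\theta)$-good for every $\theta>0$. If $p>NN_2$, Proposition \ref{good} gives $w'\in\M_N$ with
$$A(w')+(D+1)\rho(w,w')\le A(w)+2\zeta\sigma^+.$$
If $\sigma=0$, let $\sigma^+\to0$. Otherwise take $\sigma^+=\sigma$, and suppose $A(w')+D\rho>A(w)$, where $\rho=\rho(w,w')$. Then $\rho\le2\zeta\sigma$. Let $f'$ be the chart of $w'$, so that $A(w',d\log f')=0$. The choice of $f$ gives
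$$\sigma\le A(w,d\log f')\le A(w)-A(w')+2nN\rho\le2\zeta(D+2nN)\sigma<\sigma,$$
which is absurd.
\end{proof}

\section{\bf Seminorms bounded under Frobenius}

In this section we find a non-lc divisor in characteristic $p$ without using a resolution.

\subsection{Setting}
Let $k\subset\kappa\subset G$ be finitely generated extensions, with $k$ F-finite of characteristic $p$. Forms are rational sections of canonical sheaves over $k$, and $q$ runs through the powers of $p$. Fix an isomorphism $F^!k\simeq k$. The traces of Frobenius are then $q^{-1}$-linear maps $\mathcal C_q$ on forms. They commute with Grothendieck traces. On a normal variety $Y$ they send $H^0(K_Y+qD)$ into $H^0(K_Y+D)$.

Fix $\Omega=\beta^{-1/I}\omega$ on $G$ and put
$$\psi_q(y)=\mathcal C_q(\beta^{\lfloor q/I\rfloor}y\omega)/\omega.$$
Call a ring $R$ \emph{adapted} if it is regular and essentially of finite type over $\kappa$, has fraction field $G$, has $\beta$ as a unit, and satisfies $\omega_R=R\omega$. Then $\psi_q$ generates $\operatorname{Hom}_R(R^{1/q},R)$. In particular it is surjective and preserves no non-zero prime ideal.

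Seminorms are ultrametric, submultiplicative and equal to $1$ on $\kappa^\times$. We write $\|y\|_{\rm sp}=\lim\|y^j\|^{1/j}$. Let $S$ be a $\kappa$-algebra with fraction field $G$. A seminorm on $S$ is \emph{$a$-bounded} if there are $0\ne\tau\in S$ and $C$ such that, for all $q$ and all $y\in S$,
\begin{equation}\label{bdd}
\psi_q(\tau y)\in S,\qquad\|\psi_q(\tau y)\|^q\le C\exp(aq)\|y\|.
\end{equation}

\begin{prop}\label{nonlc}
Suppose $S$ has an $a$-bounded seminorm with $a<0$, and $\|y\|_{\rm sp}>0$ for $y\neq0$. Then there is a prime divisor $P$ on a normal model of $G$, with $\ord_P$ trivial on $\kappa$, such that $1+\ord_P\Omega<0$.
\end{prop}

\begin{proof}
\emph{Step 1.} We pass to the spectral seminorm. Choose a finitely generated $S_0\subset S$ and $0\neq b\in S_0$ such that $S_0[1/b]$ is adapted and has $\tau$ as a unit. Take $c\in S_0[1/b]$ with $\mathcal C_p(c\omega)=\omega$, and put $c_q=\tau^{-1}\beta^{-\lfloor q/I\rfloor}c^{(q-1)/(p-1)}$. Then $\psi_q(\tau c_q)=1$.

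After replacing $b$ by a power, $b^qc_q$ is a product of $O(q)$ elements of a fixed finite subset of $S_0$. Apply (\ref{bdd}) to $by=\psi_q(\tau b^qc_qy^q)$ and let $q\to\infty$. We get
\begin{equation}\label{unif}
\|by\|\le C'\|y\|_{\rm sp}.
\end{equation}
So $\|\cdot\|_{\rm sp}$ is $a$-bounded, with $b\tau$ in place of $\tau$.

\emph{Step 2.} Let $\nu$ be a power-multiplicative seminorm satisfying (\ref{bdd}), and suppose $\nu(x)\ne0$. We claim there is a multiplicative seminorm $|\cdot|\le\nu$ with $|x|=\nu(x)$ which satisfies (\ref{bdd}) with the same $\tau,C,a$.

If $\nu(z)\neq0$, put $\nu_z(y)=\lim_j\nu(yz^j)/\nu(z)^j$. This is a power-multiplicative seminorm below $\nu$. Both $z$ and all $\nu$-multiplicative elements are multiplicative for it, with unchanged values \cite[\S1.3.2]{BGR}. It satisfies (\ref{bdd}) because $\psi_q(z^{qj}y)=z^j\psi_q(y)$.

Consider the power-multiplicative seminorms below $\nu_x$ which satisfy (\ref{bdd}) and for which $x$ is multiplicative of value $\nu(x)$. By Zorn's lemma there is a minimal one. It is fixed by all the operations above, so it is multiplicative.

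Apply the claim to $\|\cdot\|_{\rm sp}$ and $x=b$. The kernel of the result gives a $\psi_p$-stable prime of $S_0[1/b]$, so it is zero. We thus have an $a$-bounded absolute value $|\cdot|$ on $G$, for which we may take $\tau=1$.

\emph{Step 3.} Suppose $|\cdot|$ is monomial on a purely transcendental subfield $\kappa'=\kappa(y_1,\dots,y_j)$, with $\log|y_i|\in\Q$, and that $G/\kappa'$ is not algebraic. We show how to raise $j$ by one while keeping $a<0$.

Choose an adapted finitely generated $\kappa'$-algebra $R$, filtered by the degree in its generators. Since $\kappa'$ is F-finite, $\psi_q(R_M)\subset R_{M/q+C_1}$ for some $C_1$ independent of $q$. For $t\ge0$ put
\begin{align*}
\|y\|_t&=\inf\Big\{\max_i|y_i|\exp(ti):y=\sum y_i,\ y_i\in R_i\Big\}\\
&=\max_{M\ge0}\ \exp(tM)\operatorname{dist}(y,R_{M-1}),
\end{align*}
where $R_{-1}=0$. This norm is $(a+C_1t)$-bounded. By the second formula, its spectral norm $\nu_t$ is log-convex in $t$. Also $|y|\le\nu_t(y)\le|y|\exp(t\deg y)$, so $\nu_t(y)$ is continuous in $t$. Fix $t_0>0$ with $a+C_1t_0<0$. Inequality (\ref{unif}) holds with $b=1$, uniformly for $t\le t_0$.

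We claim that $\nu_{t_0}\ne|\cdot|$. Otherwise (\ref{unif}) gives $\operatorname{dist}(y,R_M)\le|y|/3$ for a fixed $M$ and all $y$. So $R_M$ is dense in $R$, and the completion $\hat G$ is finite over $\hat\kappa'$. Hence
$$[\hat G:\hat G^p]\le[\kappa':\kappa'^p]<[G:G^p].$$
But $\psi_p$ is continuous, so it extends $p^{-1}$-linearly to $\hat G$. A basis of $G/G^p$ has a dual basis for the pairing $\psi_p(yy')$. It therefore remains independent over $\hat G^p$, a contradiction.

So for some $x\in R$ the numbers $\log\nu_t(x)$, $0\le t\le t_0$, fill an interval of positive length. For each irrational value, Step 2 gives a multiplicative seminorm with this value at $x$. It agrees with $|\cdot|$ on $\kappa'$, and irrationality forces it to be monomial on $\kappa'[x]$. Let these values tend to a rational number, and take a pointwise limit by Tychonoff's theorem. The limit is multiplicative, monomial on $\kappa'[x]$ and $(a+C_1t_0)$-bounded. Its kernel is zero, as in Step 2.

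\emph{Step 4.} Starting from $j=0$, we reach the case where $G/\kappa'$ is finite. The absolute value is not trivial, because $a<0$. So it equals $\exp(-\lambda\ord_P)$ with $\lambda>0$. Computing in the valuation ring of $P$ gives
$$\sup_y\big(\ord_Py-q\ord_P\psi_q(y)\big)=(q-1)(1+\ord_P\omega)-\lfloor q/I\rfloor\ord_P\beta.$$
Dividing by $q$ and letting $q\to\infty$, we find $\lambda(1+\ord_P\Omega)\le a<0$.
\end{proof}

\section{\bf Comparison of thresholds}

We return to a ground field $K$. No condition is imposed on $p$ in this section.

Let $T$ be a base with function field $L$, let $F/L$ be regular, and let $\Omega$ be a $\Q$-form of $F/K$. We say the \emph{zeros of $\Omega$ are bounded by $bH$} if $\Div_Y\Omega\le bH|_Y$ on some normal model $Y$ of $F$ which is projective over an open $U\subset T$ whose complement has codimension $\ge2$.

\begin{thm}\label{compare}
Let $v_0,\dots,v_s$ be valuations of $F/K$, and let $\lambda_1,\dots,\lambda_s\ge0$ have sum $1$. Put $\ell=\sum\lambda_jv_j-v_0$. Suppose that $b,\eta\ge0$ and
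\begin{itemize}
\item the zeros of $\Omega$ are bounded by $bH$,
\item $v_0|_L$ is monomial in a chart $f$ of degree $\le N$,
\item $v_0$ minimises $A(\cdot,\Omega)$ among the valuations extending $v_0|_L$, and
\item $\ell\le\eta M$ on $V_M\setminus\{0\}$ for all $M$.
\end{itemize}
Then
$$A(v_0,\Omega)\le\sum\lambda_jA(v_j,\Omega)+(b+1+nN)\eta-\sum_i\ell(f_i).$$
\end{thm}

The passage from characteristic $p$ to mixed characteristic rests on Bhatt's vanishing theorem \cite{Bh}, in the form \cite[Corollary 3.7]{BMP}. If $\X$ is integral and proper over $\OO$ and $\mathcal L$ is big and semi-ample, then $H^i_{\mathfrak m}(\X^+,\mathcal L^{-1})=0$ for $i<\dim\X$. Here $\X^+$ is the absolute integral closure, and the support is the closed fibre.

\begin{lem}\label{lift}
Let $v_0$ be a valuation of $F/K$ with residue field $G$. There are a finite set $W$ of $v_0$-units and a form $\theta\neq0$ on $G$ with the following property. Let $\X$ be a normal projective $\OO$-model on which $v_0$ is a divisor $E$, let $g$ be a $v_0$-unit with residue $\bar g$, and let $q$ be a power of $p$. Then there is a form $\Theta$ with at most a simple pole along $E$, with residue $\mathcal C_q(\bar g\theta)$, such that for all other prime divisors $P$ on $\X$,
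$$1+\ord_P\Theta>\frac1q\min_{h\in W}\ord_P(gh).$$
\end{lem}

\begin{proof}
\emph{Step 1.} Choose units $t_1,\dots,t_m$ whose residues are a transcendence basis of $G/k$. Let $W$ consist of their monomials of degree $\le m+1$. Consider the normal projective $k$-varieties $E'$, with function field finite over $G$, on which $\bar t$ defines a morphism to $\PP^m$. Let $H'$ be the pullback of the hyperplane at infinity.

The space $\Tr H^0(K_{E'}+(m+1)H')$ is non-zero. Indeed, finitely many $\theta_i\in H^0(K_{E'}+aH')$ span the forms of $E'$ over $k(\bar t)$. Take $q\ge a$. Since $\Tr\mathcal C_q\ne0$, one of the forms $\mathcal C_q(c\bar t^\alpha\theta_i)$, with $c\in k$ and $\alpha\in[0,q)^m$, has non-zero trace. It lies in $H^0(K_{E'}+(m+1)H')$.

These trace spaces are finite-dimensional and form a directed decreasing family. Choose $\theta\neq0$ in their intersection.

\emph{Step 2.} Passing to a higher model, we may assume that $gW$ generates an invertible sheaf $\OO_\X(\mathcal H)\subset F$. Then $\mathcal H$ is big and free, and does not contain $E$. Put $\mathcal N=\OO_\X(\lfloor-\mathcal H/q\rfloor)$ and $\mathcal Q=\mathcal N/\mathcal N(-E)$. We have an exact sequence
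$$H^m_{\mathfrak m}(\X,\mathcal N)\to H^m(E,\mathcal Q)\xrightarrow{\partial}H^{m+1}_{\mathfrak m}(\X,\mathcal N(-E)).$$
The first group dies in $H^m_{\mathfrak m}(\X^+,-\mathcal H/q)=0$. Since $\ker\partial$ is finite-dimensional, it dies in $H^m(E',-\mathcal H/q)$ for some normal finite cover $E'\to E$ on which $\mathcal H/q$ is Cartier.

Write $\theta=\Tr\theta'$ as in Step 1. Then $\mathcal C_q(\bar g\theta')\in H^0(K_{E'}+\mathcal H/q)$. Its trace $\mathcal C_q(\bar g\theta)$, viewed as a functional on $H^m(E,\mathcal Q)$, therefore kills $\ker\partial$. By Grothendieck and Matlis duality it is the residue of a section $\Theta$ of $K_\X+E+\lceil\mathcal H/q\rceil$. No completion is needed, because $\pi$ kills residues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
\emph{Step 1.} We make some reductions. By (A3), a Gauss base change preserves the hypotheses, so we may assume $e(v_0)=1$. Write $\Omega=\beta^{-1/I}\omega$. Scaling by powers of $\pi$, we arrange $A(v_0,\omega)=v_0(\beta)=v_0(f_i)=0$.

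Next, replace $Y$ by $\PP(\OO_Y\oplus\mathcal A)$, with $\mathcal A$ ample and with fibre coordinate $z$. Replace $\Omega$ by $\Omega\wedge d\log z$, and extend each $v_j$ monomially with $v_j(z)=0$. By (A1) and (A2) the hypotheses and the conclusion are unchanged. Now $Y$ has a prime Cartier divisor $D$, the positive section, with $\Div_Y\Omega\le bH-D$. Put
$$R_{m,M}=\{g\in F:\Div_Yg\ge-mD-MH\}\cup\{0\},\qquad m,M\in\R^{\ge0}.$$
The union $R$ of these spaces has fraction field $F$.

\emph{Step 2.} We claim that there is $\Lambda\ge0$ with $\ell\le\eta M+\Lambda m$ on $R_{m,M}\setminus\{0\}$. Taking powers, we may assume $m,M$ are integers. Choose a transcendence basis $y$ of $F/L$, and put $\delta=[F:L(y)]$. Let $\xi_j$ be the monomial extension of $v_j|_L$ with $\xi_j(y)=0$. Applying \ref{izumi} over $(L,v_j|_L)$ to $v_j$ and the extensions of $\xi_j$ gives
$$\delta\,v_j(g)=\xi_j(\operatorname{Nm}g)+O(m).$$
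For a fixed $0\neq Q\in L[y]$, the function $Q^m\operatorname{Nm}g$ is a polynomial in $y$ with coefficients in $V_{\delta M+O(m)}$. Apply the last hypothesis to a coefficient of least $v_0$-value. This proves the claim.

\emph{Step 3.} For a $v_0$-unit $g\in R$, let $m,M$ be minimal with $g\in R_{m,M}$. Put
$$\wt g=\ell(g)-\eta M-\Lambda m\le0.$$
This is superadditive, and $\wt f_i\ge\ell(f_i)-\eta N$. Let $G$ be the residue field of $v_0$ and let $\kappa=k(\bar f)$. Let $S\subset G$ be the $\kappa$-span of the residues of the $v_0$-units in $R$. Its fraction field is $G$. Define a seminorm on $S$ by
$$\|y\|=\inf\Big\{\max_i\exp(-\wt g_i):y=\sum c_i\bar g_i,\ c_i\in\kappa\Big\}.$$
Every non-zero element has norm at least $1$. Let $\bar\omega$ be the residue of $\omega/\pi$, and define $\psi_q$ using $\bar\Omega=\bar\beta^{-1/I}\bar\omega$.

\emph{Step 4.} We show that this seminorm is $a$-bounded, where $a$ is the right hand side of the asserted inequality. Take $W,\theta$ from Lemma \ref{lift}. Multiplying both by a suitable $v_0$-unit, we may assume $W\cup\beta^{-1}W\subset R_{m_0,M_0}$ and $\tau:=\theta/\bar\omega\in S$.

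Let $g\in R_{m,M}$ be a $v_0$-unit. Apply the lemma to $\beta^{\lfloor q/I\rfloor}g$, on a model containing all the $v_j$ and all the prime divisors of $Y$. The function $g'=\pi\Theta/\omega$ has residue $\psi_q(\tau\bar g)$. For a prime divisor $P$ on $Y$,
$$\ord_Pg'>-1-\ord_P\Omega-\tfrac1q\ord_P\big((m+m_0)D+(M+M_0)H\big).$$
Orders are integers and $\Div_Y\Omega\le bH-D$, so
$$g'\in R_{(m+m_0)/q,\ (M+M_0)/q+b+1}.$$
The inequality at $v_j$ gives $v_j(g')\ge(v_j(g)-C)/q-A(v_j,\Omega)$, with $C$ independent of $g$ and $q$. So if $\bar g'\ne0$, then
$$\wt g'\ge\frac{\wt g-C'}q-\sum\lambda_jA(v_j,\Omega)-(b+1)\eta.$$
Finally, $\kappa$ is spanned over $\kappa^q$ by the elements $\bar c\bar f^\alpha$ with $c\in\OO^\times$ and $\alpha\in[0,q)^n$. These satisfy $\wt(cf^\alpha)\ge q\sum(\ell(f_i)-\eta N)$. Applying the estimate to the elements $cf^\alpha g$ proves (\ref{bdd}).

\emph{Step 5.} We must show $a\ge0$. Otherwise Proposition \ref{nonlc} gives $P$ with $1+\ord_P\bar\Omega<0$. The valuation $\ord_P$ is trivial on $\kappa$, hence on the residue field of $v_0|_L$.

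Choose a model of $F$ over the valuation ring of $v_0|_L$ on which $v_0$ is a divisor $E$ and $P$ is centred in codimension one on $E$. Localise there and resolve the resulting surface \cite{L}. We get a regular local ring with parameters $y_1,y_2$ such that $E=(y_1=0)$, $y_2|_E$ is a uniformiser for $P$, and the divisors of $\pi,\beta,\omega$ are supported on $y_1y_2=0$.

The number $1+\ord(\Omega/\pi)$ is $0$ along $y_1=0$. By adjunction it is $1+\ord_P\bar\Omega$ along $y_2=0$. So it is negative along the exceptional divisor of the blowup of the closed point. That divisor defines a valuation $v$ extending $v_0|_L$ with $A(v,\Omega)<0=A(v_0,\Omega)$, a contradiction.
\end{proof}

\section{\bf Towers with bounded fibres}

\subsection{Towers}
We define a \emph{tower of length $h$ and size $r$} over $K$ recursively. It consists of a regular extension $F/K$ and an lc $\Q$-form $\Omega$. If $h=0$, then $F=K$. If $h>0$, we are also given a base $T$ of size $r$ with function field $L\subset F$, such that
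\begin{itemize}
\item $(F,\Omega/dx)$ is a tower of length $h-1$ and size $r$ over $L$, and
\item the zeros of $\Omega$ are bounded by $rH$.
\end{itemize}
Towers are stable under extension of the ground field. Towers of equal length have a product, formed level by level, with $H=\sum\operatorname{pr}_j^*H_j$ and $\Omega=\bigwedge\Omega_j$. It has the same length, and its size is bounded in terms of $r$ and the number of factors.

\begin{thm}\label{tower}
Given $h,r$, there are $p_2$ and $c>0$ such that the following hold for towers of length $h$ and size $r$ over a ground field with $p>p_2$, normalised so that $\pi$ has value $1$.
\begin{enumerate}
\item The infimum $\mu(\Omega)$ is attained at a tame valuation $v$, with $e(v)$ bounded in terms of $h,r$ and the index of $\Omega$.
\item For at most $r$ towers, $\mu(\bigwedge\Omega_j)=\sum\mu(\Omega_j)$.
\item Let $d=\trdeg F/K$, $t\in\R$ and $\epsilon\in(0,1]$. If $e(v)(A(v,\Omega)+t)\ge\epsilon$ for all $v$, then $\mu(\Omega)+t\ge c\,\epsilon^{2^d}$.
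\end{enumerate}
\end{thm}

\begin{proof}
We use induction on $h$, for all $r$ simultaneously. The case $h=0$ is trivial. For a valuation $w$ of $L$ put
$$\varphi(w)=\inf\{A(v,\Omega):v|_L=w\}.$$
By (A1) and induction, this infimum is attained. Throughout, $p$ is assumed large in terms of $h,r$.

\emph{Step 1.} We show that $\mu(\Omega)=\inf_{\M_N}\varphi$ for some $N=N(r)$. Put $D=2(r+n+2)$, take $N$ from Theorem \ref{approx}, and put $j=2nN+1$. On the $j$-fold product of $F$ over $L$ consider
$$\Omega^{(j)}=dx\wedge\bigwedge_{i=1}^j\operatorname{pr}_i^*(\Omega/dx).$$

Its zeros are bounded by $j(r+n+1)H$. To see this, remove a subset of codimension $\ge2$ so that $U$ is smooth and $Y\to U$ is flat. A codimension one point of the fibre power projects to regular points of $Y$. There the relative dualising sheaf is the tensor product of those of the factors. Normalisation only adds poles, and $-\Div dx\le(n+1)H$.

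By (1) and (2) in length $h-1$, the infimum of $A(\cdot,\Omega^{(j)})$ over $w$ is attained and equals $A(w)+j(\varphi(w)-A(w))$. Let $w'\in\M_N$, and apply Theorem \ref{compare} with $s=1$ and $\eta=\rho=\rho(w,w')$. Dividing by $j$, we get
\begin{align*}
\varphi(w')-\varphi(w)&\le(1-\tfrac1j)\big(A(w')-A(w)\big)+(r+n+2)\rho\\
&\le(1-\tfrac1j)\big(A(w')+D\rho-A(w)\big).
\end{align*}
Theorem \ref{approx} now proves the claim. Applied to $\Omega$ itself, Theorem \ref{compare} also gives
\begin{equation}\label{lip}
\varphi(w')\le\varphi(w)+(r+1+2nN)\rho(w,w')\qquad(w'\in\M_N).
\end{equation}

\emph{Step 2.} Fix a chart $f$ of degree $\le N$. We describe the valuations that are monomial in $f$. By B\'ezout's theorem there is a non-zero $J\in K[f]$ of bounded degree such that the normalisation of $K[f,1/J]$ in $L$ is \'etale and contains the $x_i$.

Choose a $\Z^n$-periodic rational triangulation of $\R^n$ which refines the hyperplanes $\langle m,\xi\rangle\in\Z$, for $m\in\Z^n$ with $|m_i|\le\deg J$, and whose cones in $\R^n\times\R^{\ge0}$ are regular. It need only depend on $r$. A maximal simplex $\Pi$ defines a regular toric $\OO$-scheme. At its closed stratum there are parameters $u_0,\dots,u_n$ which are monomials in $\pi$ and $f$. A single term of $J$ dominates on the interior of $\Pi$, so $J$ is a monomial times a unit there.

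As $[L:K(f)]<p$, Abhyankar's lemma applies. It embeds the Galois closure of $L/K(f)$ in the fraction field of the strict henselisation with roots of the $u_i$ adjoined. Each embedding of $L$ gives a family of monomial valuations $w_\xi$, $\xi\in\Pi$, with $w_\xi(f)=\xi$. Every valuation of $L$ that is monomial in $f$ occurs in such a family, for some $\Pi$.

A non-zero $g\in V_M$ is integral over $K[x]$, so it has poles only along the $u_i$. Thus $\xi\mapsto w_\xi(g)$ is concave and piecewise affine. By (\ref{charpoly}) its slopes are $O(M)$. Hence $\rho(w_\xi,w_{\xi'})\le C|\xi-\xi'|$.

\emph{Step 3.} We prove (1). On the rational points of $\Pi$, the function $\xi\mapsto\varphi(w_\xi)$ is convex, by Theorem \ref{compare} with $\eta=0$. By (\ref{lip}) it has a bounded Lipschitz constant. Extend it continuously to $\Pi$. By induction there is an integer $I'$, depending only on $h,r$ and the index, such that its values on $\frac1m\Z^n\cap\Pi$ lie in $\frac1{mI'}\Z$ for every $m$.

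By convexity, difference quotients with step $1/m$ converge to the gradient at each point of differentiability. So the gradient lies in a bounded subset of $\frac1{I'}\Z^n$. The function is therefore a maximum of finitely many affine functions. Evaluating with two large coprime $m$ shows that their constant terms lie in $\frac1{I'}\Z$. Hence the minimum on $\Pi$ is attained at a point with bounded denominator.

The minima for all charts, simplices and embeddings thus lie in one discrete set. They are bounded below by (A4). So $\mu(\Omega)=\varphi(w)$ for some $w\in\M_N$ with $e(w)$ bounded. This $w$ is tame, and induction over $(L,w)$ finishes (1).

\emph{Step 4.} We prove (2). Take tame minimisers on the factors. They have a common extension to the product which is monomial in the union of their transcendence bases and is tame. By (A2) this gives $\mu(\bigwedge\Omega_j)\le\sum\mu(\Omega_j)$.

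Conversely, apply Step 3 to the product tower. Its base has function field $L=L_1L_2\cdots$, and we get a minimising $w$ which is monomial in a chart $f$ of bounded degree. Put $w_j=w|_{L_j}$. We claim that $w$ is tame over $L_j$ and that $w_j$ is tame over $K$.

Choose $g\subset f$ such that $\tilde g$ is a transcendence basis of $\tilde L/\tilde L_j$. Since $[L:L_j(g)]$ is bounded, the first assertion follows. Each $f_i$ satisfies an equation over $L_j[g]$ whose coefficients are polynomials of bounded degree in the coordinates of $T_j$. Take initial forms. Then $\tilde f_i$ is algebraic over the field generated by $\tilde K$, $\tilde g$ and the initial forms of these coefficients. Counting transcendence degrees, we find among the coefficients a transcendence basis of $L_j$ in which $w_j$ is monomial. Its degrees are bounded, so $w_j$ is tame.

Let $dx_j$ denote the coordinate form of $T_j$. Apply (2) in length $h-1$ over $(L,w)$, and then (A3). This gives
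$$\varphi(w)\ge A\Big(w,\bigwedge dx_j\Big)+\sum\big(\varphi_j(w_j)-A(w_j,dx_j)\big).$$
Since the $w_j$ are tame, (A2) gives $A(w,\bigwedge dx_j)\ge\sum A(w_j,dx_j)$. Hence $\varphi(w)\ge\sum\mu(\Omega_j)$.

\emph{Step 5.} We prove (3). Induction over $(L,e(w)w)$ shows that for every $w$,
$$e(w)(\varphi(w)+t)\ge\epsilon_1:=c_1\epsilon^{2^{d-n}},$$
where $0<c_1\le1$ depends only on $h,r$. Let $w\in\M_N$ minimise $\varphi$, with chart $f$. Given $Q\in\N$, Dirichlet's theorem provides $m\le Q^n$ and $\xi'\in\frac1m\Z^n$ with $|\xi'_i-w(f_i)|\le1/mQ$. Lift the monomial valuation with weights $\xi'$ to $w'\in\M_N$ by Lemma \ref{finite}. Then $e(w')\le m[L:K(f)]$, and (\ref{lip}) gives
$$\epsilon_1\le e(w')(\varphi(w')+t)\le CQ^n(\mu(\Omega)+t)+C/Q,$$
with $C\ge1$ depending only on $r$. Take $Q=\lceil2C/\epsilon_1\rceil$. We obtain $\mu(\Omega)+t\ge c_2\epsilon_1^{n+1}$. This suffices because $n+1\le2^n$.
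\end{proof}

\section{\bf Fano type fibrations}

We use two theorems of Birkar, applied after extension to an algebraic closure. First, if $Y\to S$ is a Fano fibration with $Y$ $\epsilon$-lc and $K_S$ $\Q$-Cartier, then $S$ is $\delta$-lc, with $\delta$ depending only on $\epsilon$ and the relative dimension \cite[Corollary 1.2]{B2}. Second, $\epsilon$-lc Fano varieties of a given dimension are bounded \cite[Theorem 1.1]{B1}. So a bounded multiple of $-K$ on them is very ample of bounded degree. Here $\epsilon$ will depend only on $d$.

\begin{lem}\label{exists}
Let $(Y,B)$ be a geometrically integral projective klt pair of dimension $d$ over a field $K$ of characteristic zero. Suppose $B=-\Div\Omega$ is big, for a $\Q$-form $\Omega$. Then $(K(Y),\Omega)$ is a tower of length $\le d$ and of size depending only on $d$.
\end{lem}

\begin{proof}
The MMP of \cite{BCHM} for Fano type varieties is available over $K$ by Galois descent. Replace $Y$ by a small $\Q$-factorialisation, and then by a $\Q$-factorial terminal model of that variety. The crepant pullback of $B$ stays effective and big. So $Y$ is terminal and of Fano type.

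Put $S_0=Y$. Given $S_i$ of positive dimension, run a $K_{S_i}$-MMP to get $S_i\dashrightarrow S_i'$ and a Mori fibre space $S_i'\to S_{i+1}$. The variety $S_{i+1}$ is $\Q$-factorial and of Fano type \cite[Lemma 2.8]{PS}. By the first theorem above, all the $S_i$ and $S_i'$ are $\delta(d)$-lc. By the second, the generic fibre of $S_i'\to S_{i+1}$ is a base of bounded size.

It remains to bound the zeros of $\Omega$. It is enough to find birational contractions $Y\dashrightarrow Y_i$, with $Y_i$ $\Q$-factorial, such that $Y_i\to S_i'$ is a morphism. Then $\Div_{Y_i}\Omega\le0$. Start with $Y_0=S_0'$. Given $Y_{i-1}\to S_i$, pull an ample divisor of $S_i'$ back to $S_i$ and then to $Y_{i-1}$. This does not change its section ring. So a good minimal model $Y_i$ of this divisor maps to $S_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Make $K=K(Z)$ a ground field using $\ord_P$. Take a normal projective $\OO$-model $X'$ of the generic fibre which maps to $X$, and let $K_{X'}+B'$ be the pullback of $K_X+B$. It is $\Q$-linearly trivial, so $B'=-\Div_{X'}\Omega$ for a $\Q$-form $\Omega$ of $K(X)/K$. If $E$ dominates $P$ and defines the valuation $v$, then
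$$a(E,X,B)=e(v)(A(v,\Omega)+1).$$
Thus $t_P=\mu(\Omega)+1$. Apply Lemma \ref{exists} to the generic fibre, and then Theorem \ref{tower}(1) and (3) with $t=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{shok}]
If the residue field of $P$ has positive characteristic, it is F-finite of characteristic $>p_0$, and Theorem \ref{main} applies. Otherwise $P$ is a divisor over the fibre of $Z$ at the generic point of the base ring. After extending the field to an algebraic closure, apply \cite[Theorem 1.1]{B2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mult}]
Choose $m\ge2$ and sections $s_0,\dots,s_l$ generating the line bundle $\OO_X(-mK_X)$. Extend $K$ to $K(t_0,\dots,t_l)$, with the monomial valuation of weights zero. On the base change $X'$ put $B'=\frac1m\Div(\sum t_is_i)$. The generic fibre of $(X',B')$ is klt by Bertini's theorem.

Let $E'$ be a vertical divisor over $X'$, with valuation $v$ normalised by $v(\pi)=1$. Let $E$ be the divisor defined by $v|_{K(X)}$. Say $s_0$ is a generator at the centre of $v$, and put $t=\sum t_is_i/s_0$. Use $t,t_1,\dots,t_l$ as coordinates in (A1) and (A2). Since $v(t)\ge0$,
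$$\frac{a(E',X',B')}{e(v)}\ge\frac{a(E,X,0)}{e(v|_{K(X)})}+\Big(1-\frac1m\Big)v(t)\ge\frac{\epsilon}{e(v)}.$$
So Theorem \ref{main} applies to $(X',B')$. A component of the closed fibre has log discrepancy $1$, and the base change does not alter its multiplicity $e$. Hence $1/e\ge c\,\epsilon^{2^d}$.
\end{proof}

\end{document}
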